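\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\Ue}{U_{\rm eff}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Nonlinear boundary layers and wall laws for the Navier--Stokes system\\ over rough boundaries at arbitrary Reynolds number}
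\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} This paper concerns stationary, horizontally periodic solutions of the three-dimensional Navier--Stokes system above a rough wall, when the Reynolds number based on the size of the roughness is not small. We prove that the nonlinear boundary layer problem has a solution for every prescribed shear. We also prove that every solution with subquadratic growth converges exponentially to a shifted Couette flow, on a length scale that is polynomial in the shear. The shifts define a nonlinear wall law, which is tangent to the Navier law at zero shear. As an application, we justify this wall law for all periodic stationary flows in a pressure-driven rough channel. Neither smallness of the shear nor regularity of the wall is assumed.

\section{Introduction}

\subsection{Motivations}
A viscous flow along a rough wall is governed by the roughness Reynolds number $k^+=\ep\sqrt{\tau}/\nu$. Here $\ep$ is the size of the roughness, $\tau$ is the wall stress per unit density, and $\nu$ is the viscosity. In hydrodynamics, the effect of the wall is described by a shift of the mean velocity profile that depends nonlinearly on $k^+$, while the shape of the profile away from the wall is unchanged; see the review \cite{Jim}. The mathematical theory of wall laws covers small $k^+$. The flow near the wall then solves the Stokes system to leading order, and the shift is linear in the shear. Our goal is a theory of stationary flows for every value of $k^+$.

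We choose units in which $\ep=\nu=1$. Let $\T=(\R/2\pi\Z)^2$, and write points of $\T\times\R$ as $(x,y)$. We consider an open set $\Omega\subset\T\times\R$ with boundary $\Gamma$ such that
\begin{equation}\label{thick}
\T\times(0,\infty)\subset\Omega\subset\T\times(-1,\infty).
\end{equation}
Vectors of $\R^2$ are identified with horizontal vectors of $\R^3$. For a constant driving force $G\in\R^2$, the system under study is
\begin{equation}\tag{NS}\label{NS}
\left\{
\begin{array}{ll}
-\Delta u+u\cdot\nabla u+\nabla p=G&\text{in }\Omega\\
\nabla\cdot u=0&\text{in }\Omega\\
u=0&\text{on }\Gamma .
\end{array}\right.
\end{equation}
Both $u$ and $p$ are periodic in $x$. The nonlinear boundary layer problem is the following. Given $\lambda\in\R^2$, find a solution with $G=0$ and a vector $b\in\R^2$ such that
\begin{equation}\label{cell}
u(x,y)-\lambda y\to b\qquad\text{as }y\to\infty .
\end{equation}
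In these units $|\lambda|=(k^+)^2$. Cell problems of this kind are used to compute wall laws numerically; see e.g.\ \cite{MPV}.

If the convection term is dropped, one finds $b=M\lambda$ with a matrix $M$ depending only on $\Omega$. This is the Navier wall law. It was derived for periodic walls in \cite{APV,ABLS,JM01,JM03} and for random or almost periodic walls in \cite{BG,GV,GM,HLZ}; see \cite{LP} for a recent extension to wedges. Local versions follow from the large-scale regularity theory of \cite{HP,HPZ}. That theory allows large solutions, but its building blocks are Stokes boundary layers, and they describe the flow only when $\ep$ is small compared with an inverse power of the size of the solution. Higaki and Zhuge \cite{HZ}, whose paper is our starting point, constructed Stokes boundary layers of all orders. They deduced large-scale regularity, Liouville theorems and linear wall laws of all orders. Inertia has been included perturbatively. Marciniak-Czochra and Mikeli\'c \cite{MM} obtained a quadratic correction to the slip law over a porous bed, and Dalibard and G\'erard-Varet \cite{DG} constructed nonlinear Ekman layers for small data.

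For large $\lambda$, the problem \eqref{NS}, \eqref{cell} has the same difficulty as Leray's problem in a pipe. The energy balance for $u-\lambda y$ contains a production term that has no sign, is larger than the dissipation, and is present at all heights. In a pipe, Ladyzhenskaya and Solonnikov \cite{LS} constructed solutions with locally bounded energy for every flux, but their proof of convergence to the laminar flow needs small flux; see \cite[Chapter XIII]{Galdi}, and \cite{GGKRS} for recent progress. To our knowledge, neither the solvability of \eqref{NS}, \eqref{cell} nor the behavior of its solutions at infinity was known for large $\lambda$, even for smooth walls in two dimensions. We settle both questions in three dimensions.

\subsection{Assumptions and statements of results}
Condition \eqref{thick} is our only assumption on $\Omega$. In particular, we do not need the John condition of \cite{HPZ,HZ}. We put $\Omega_H=\Omega\cap\{y<H\}$ and write $u=(u_h,u_3)$. A bar denotes the average over $x\in\T$. Weak solutions are defined in Subsection \ref{sub.not}; they are smooth for $y>0$. Averaging the horizontal part of \eqref{NS} gives
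\begin{equation}\label{stress}
\ol{\partial_yu_h-u_3u_h}=\lambda-Gy,\qquad y>0,
\end{equation}
for some $\lambda\in\R^2$. We call $\lambda$ the \emph{wall stress} of $u$.

\begin{definition}\label{def.bl}
A \emph{boundary layer} with shear $\lambda$ and slip $b$ is a weak solution of \eqref{NS} in $\Omega$ with $G=0$ such that $u-\lambda y-b$ and its gradient tend to zero, uniformly in $x$, as $y\to\infty$. The \emph{wall law} $\W(\Omega)\subset\R^2\times\R^2$ is the set of all pairs $(\lambda,b)$ for which a boundary layer exists.
\end{definition}

By \eqref{stress}, the shear of a boundary layer equals its wall stress. Our first result is the existence of boundary layers at every Reynolds number.

\begin{theorem}\label{thm.exist}
Let $\Omega$ satisfy \eqref{thick}. For every $\lambda\in\R^2$ there is a boundary layer with shear $\lambda$. If $\Omega$ is invariant under translations in $x_2$ and $\lambda_2=0$, it can be chosen independent of $x_2$ and with $u_2=0$.
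\end{theorem}

The core of the paper is the following a priori estimate, which holds for every solution.

\begin{theorem}\label{thm.reg}
There are absolute constants $\delta_0>0$, $C_0\ge1$ and $N\ge1$ with the following property. Let $\Omega$ satisfy \eqref{thick}, and let $\Lambda\ge1$, $L=C_0\Lambda^N$ and $H\ge L$. Let $u$ be a weak solution of \eqref{NS} in $\Omega_H$ with $G=0$, with wall stress $|\lambda|\le\Lambda$, and with
\[
\int_{\Omega_H}|\nabla u|^2\le\delta_0H^3 .
\]
Then there are $b\in\R^2$ and $c_p\in\R$ such that $|b|+\|\nabla u\|_{L^2(\Omega_2)}\le L$ and
\begin{equation}\label{est.reg}
|u-\lambda y-b|+|\nabla(u-\lambda y)|+|p-c_p|\le Le^{-y/L}\qquad\text{for }2\le y\le H/3 .
\end{equation}
\end{theorem}

\begin{corollary}[Liouville theorem]\label{cor.liou}
A weak solution of \eqref{NS} in $\Omega$ with $G=0$ is a boundary layer if and only if
\begin{equation}\label{growth}
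\liminf_{H\to\infty}H^{-3}\int_{\Omega_H}|\nabla u|^2<\delta_0 .
\end{equation}
In that case the estimates of Theorem \ref{thm.reg} hold for all $y\ge2$, with $\Lambda=\max\{1,|\lambda|\}$.
\end{corollary}

Condition \eqref{growth} holds if $|\nabla u|=o(y)$, which is the growth allowed in the first-order Liouville theorem of \cite{HZ} for the Stokes system. Thus the only effect of the wall on the far field of a periodic stationary flow is a shift, however large $k^+$ is.

We next turn to a channel with two rough walls at rest. Let $\Omega^-$ and $\Omega^+$ satisfy \eqref{thick}, and set
\[
\mathcal C_H=\{(x,y)\in\Omega^-~|~(x,H-y)\in\Omega^+\}.
\]
A \emph{Poiseuille profile} is a function $\Ue:\R\to\R^2$ with $-\Ue''=G$. Its boundary values are
\[
(\lambda^-,b^-)=(\Ue'(0),\Ue(0)),\qquad(\lambda^+,b^+)=(-\Ue'(H),\Ue(H)).
\]

\begin{theorem}\label{thm.channel}
The constants $C_0,N$ can be chosen so that the following holds. Let $\Lambda\ge1$, $L=C_0\Lambda^N$, $H\ge L$ and $|G|H\le\Lambda$. Then \eqref{NS} has a weak solution in $\mathcal C_H$. To every weak solution $u$ one can assign a Poiseuille profile $\Ue$ and a constant $c_p$ with these properties.
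\begin{enumerate}[(i)]
\item We have $|\lambda^\pm|+|b^\pm|\le L$, and for $2\le y\le H-2$,
\begin{equation}\label{est.channel}
|u-\Ue|+|\nabla(u-\Ue)|+|p-c_p|\le Le^{-\min\{y,H-y\}/L}.
\end{equation}
\item For fixed $\Lambda$ and $\Omega^\pm$,
\[
\dist\big((\lambda^\pm,b^\pm),\W(\Omega^\pm)\big)\to0\qquad\text{as }H\to\infty,
\]
uniformly with respect to $G$ and $u$.
\end{enumerate}
\end{theorem}

\begin{remark}
Rescale the channel to have width one, so that $\ep=1/H$. Its Reynolds number is of order $(k^+/\ep)^2$. Part (ii) says that the effective flow satisfies
\[
\Big(\frac{\ep^2}{\nu}\,\partial_nu_{\rm eff},\ \frac{\ep}{\nu}\,u_{\rm eff}\Big)\in\W(\Omega^\pm)+o(1)
\]
on the two flat walls, where $n$ is the inward normal. It therefore justifies the wall law when the Reynolds number is any fixed multiple of $\ep^{-2}$. Part (i) holds up to Reynolds numbers of order $\ep^{-2-1/N}$.
\end{remark}

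Our last result compares $\W(\Omega)$ with the Navier law. Let $u^\lambda_{\rm S}$ be the Stokes boundary layer with shear $\lambda$, and let $M\lambda$ be its slip; see Subsection \ref{sub.navier}.

\begin{proposition}\label{prop.law}
The set $\W(\Omega)$ is closed, and its fiber over each $\lambda$ is nonempty and compact. Every boundary layer satisfies
\begin{equation}\label{defect}
\lambda\cdot(M\lambda-b)=\int_\Omega|\nabla(u-u_{\rm S}^\lambda)|^2 .
\end{equation}
There are absolute constants $\lambda_0,C>0$ such that, for $|\lambda|\le\lambda_0$, the boundary layer is unique and $|b-M\lambda|\le C|\lambda|^2$.
\end{proposition}

By \eqref{defect}, inertia never increases the slip in the direction of the shear. In Subsection \ref{sub.example} we show that it strictly decreases it over every non-flat two-dimensional Lipschitz graph, for every $\lambda\ne0$ across the ridges.

\begin{remark}
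We do not claim uniqueness or stability for large $\lambda$, and this is why $\W(\Omega)$ is defined as a set. The exponent $N$ given by the proof is large. Unlike the linear estimates of \cite{HZ}, our theorems concern periodic solutions only. The period may be any multiple $2\pi j$ of the period of the wall, since the rescaling $u\mapsto ju(jx,jy)$ preserves \eqref{thick} and replaces $\lambda$ by $j^2\lambda$. Finally, it is essential for the proof that the flow is stationary in the frame of the wall. Numerically, shear flows support three-dimensional states that are localized away from the wall and move relative to it \cite{EZ}.
\end{remark}

\subsection{Key ideas of the proof of Theorem \ref{thm.reg}}
We write $u=U(y)+v$, where $U=\bar u$. The proof has three parts, and none of them compares $u$ with a Stokes flow.

First, we bound $\nabla u$ uniformly in $y$ by a Saint-Venant argument in the spirit of \cite{LS}. In our setting $U$ is unbounded, and the usual estimate of the energy flux through a cross-section loses a factor $|U|$. We avoid this loss by separating the work of the wall stress from the flux. What remains involves only $v$ and the fluctuation of the pressure, and the latter is controlled by $\nabla u$ through an exponentially decaying kernel.

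Second, the energy balance shows that $U$ must become large, unless $\lambda$ is so small that the production term is harmless. Indeed, a flow that carries the stress $\lambda$ dissipates a definite amount of energy per unit height, and this energy is supplied by the growth of $\lambda\cdot U$.

Third, we show that $v$ decays wherever $|U|$ is large compared with $\nabla u$. Since the flow is stationary, the equation bounds $U\cdot\nabla v$. Hence the Fourier modes $k$ with $|U\cdot k|$ large are negligible, as are those with $|k|$ large. The remaining modes lie on a single line of $\Z^2$, so $u$ is nearly independent of one horizontal direction. The flow in the plane orthogonal to that direction is then nearly two-dimensional. Its \emph{enstrophy} balance, unlike its energy balance, has no production term. This controls $v_3$, and $v_3$ controls the production of energy.

That a strong drift selects functions constant along its streamlines is a familiar principle; see \cite{BHN}. The use of the enstrophy flux in an infinite cylinder is inspired by the work of Gallay and Slijep\v{c}evi\'c \cite{GS} on the two-dimensional evolution problem.

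\subsection{Notations and definitions}\label{sub.not}
\noindent\underline{\it Constants.} We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$.

\noindent\underline{\it Averages.} The measure on $\T$ is normalized to have mass one. We put $f^\sharp=f-\bar f$, so that $\ol{|f^\sharp|^2}\le\ol{|\nabla_xf|^2}$. We refer to this as the Poincar\'e inequality. We also set $S(y)=\T\times(y-1,y+1)$ and $y_+=\max\{y,0\}$.

\noindent\underline{\it Weak solutions.} For an open set $O\subset\T\times\R$, let $V(O)=\{\varphi\in H^1_0(O)^3~|~\nabla\cdot\varphi=0\}$. All velocity fields are extended by zero. A weak solution in $\Omega_H$ is a divergence-free field $u\in H^1(\T\times(-\infty,H))^3$ such that $\chi(y)u\in H^1_0(\Omega)^3$ for all $\chi\in C_c^\infty((-\infty,H))$, and
\begin{equation}\label{weak}
\int\nabla u:\nabla\varphi+(u\cdot\nabla u)\cdot\varphi=\int G\cdot\varphi
\end{equation}
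for all $\varphi\in V(\Omega)$ that vanish above some height less than $H$. A weak solution in $\Omega$ is a weak solution in every $\Omega_H$. A weak solution in $\mathcal C_H$ is a field $u\in V(\mathcal C_H)$ that satisfies \eqref{weak} for all $\varphi\in V(\mathcal C_H)$.

\noindent\underline{\it Mean flow and fluctuation.} For a weak solution we set
\[
U=\bar u,\qquad v=u^\sharp,\qquad q=p^\sharp,\qquad R=\ol{v_3v_h},\qquad\sigma(y)=\lambda-Gy .
\]
Since $\bar u_3$ is constant and vanishes for $y<-1$, the vector $U$ is horizontal and $v_3=u_3$. We measure the fluctuation at height $y$ by
\[
m(y)^2=\int_{S(y)}\big(|\nabla v|^2+q^2\big),\qquad
E(y)=\max_{x\in\T}\Big(\sum_{j\le3}|\nabla^jv(x,y)|+\sum_{j\le2}|\nabla^jq(x,y)|\Big).
\]

\subsection{Organization of the paper}
Section \ref{sec.unif} proves estimates that are uniform in the height. Section \ref{sec.decay} proves the decay of the fluctuation. Theorem \ref{thm.reg} and Corollary \ref{cor.liou} are deduced in Section \ref{sec.reg}. In Section \ref{sec.law} we treat the channel, construct boundary layers as limits of channel flows, and prove Proposition \ref{prop.law}.

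\section{Uniformly local estimates}\label{sec.unif}
In this section $u$ is a weak solution of \eqref{NS} in $\Omega_H$, with $H\ge16$. We put
\[
d(y)=\ol{|\nabla u|^2}(y),\qquad D(y)=\int_{-1}^yd(t)\dd t,\qquad d^*(y)=\int_\R e^{-|y-t|/2}d(t)\dd t,
\]
with the convention $d=0$ outside $(-1,H)$.

\subsection{Preliminaries}
We use three standard facts.
\begin{itemize}
\item The field $u$ is smooth in $\T\times(0,H)$ and solves \eqref{NS} there with a smooth periodic pressure; see \cite[Chapter IX]{Galdi}.
\item If $\Sigma=\T\times(t,t+1)$ and $\nabla q=\nabla\cdot F$ in $\Sigma$, where $F\in L^2(\Sigma)$ and $\bar q=0$, then $\|q\|_{L^2(\Sigma)}\lesssim\|F\|_{L^2(\Sigma)}$. This is Ne\v{c}as' inequality; see \cite[Chapter III]{Galdi}.
\item On a slab of the three-dimensional cylinder $\T\times\R$, for $s\ge1$,
\begin{equation}\label{product}
\|fg\|_{H^{s-1/2}}\le C\|f\|_{H^s}\|g\|_{H^s},
\end{equation}
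where $C$ depends on $s$ and on the width of the slab; see \cite[Chapter 4]{RS}.
\end{itemize}

For $0<y<H$, the horizontal average of \eqref{NS} gives
\begin{equation}\label{mean}
U'=\sigma+R,\qquad\bar p+\ol{v_3^2}=c_p
\end{equation}
with a constant $c_p$. The fluctuation satisfies
\begin{gather}
-\Delta v+U\cdot\nabla v+v_3U'+(v\cdot\nabla v)^\sharp+\nabla q=0,\label{fluct}\\
-\Delta q=\nabla\cdot f,\qquad f:=2v_3U'+(v\cdot\nabla v)^\sharp=2v_3U'+\nabla\cdot(v\otimes v)^\sharp.\label{pres}
\end{gather}
By the Poincar\'e inequality,
\begin{equation}\label{Rbound}
|R|\le\tfrac12\ol{|v|^2}\le\tfrac12\ol{|\nabla v|^2}\le\tfrac12d,\qquad|U'|\le d^{1/2}.
\end{equation}
The energy flux of the fluctuation is
\[
J(y)=\ol{v\cdot\partial_yv-v_3\big(q+\tfrac12|v|^2\big)}(y).
\]

\begin{lemma}[Energy identity]\label{lem.energy}
For $0<y<H$,
\begin{equation}\label{energy}
D(y)=\int_{-1}^y\sigma\cdot U'\dd t+J(y).
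\end{equation}
Consequently, for $0<y_1<y_2<H$,
\begin{equation}\label{energy.v}
\int_{y_1}^{y_2}\ol{|\nabla v|^2}\dd y=J(y_2)-J(y_1)-\int_{y_1}^{y_2}R\cdot U'\dd y .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(y)$ be smooth and equal to $1$ for $y\le0$, and let $\chi'$ be compactly supported in $(0,H)$ with $\chi=0$ near $H$. Since $\bar u_3=0$, the horizontal field $\beta=\chi'\nabla_x\Delta_x^{-1}u_3$ is well defined. It is smooth, compactly supported in $\T\times(0,H)$, and $\nabla\cdot\beta=\chi'u_3$. We take $\varphi=\chi u-\beta$ in \eqref{weak} and evaluate the terms containing $\beta$ by the pointwise equation. This gives
\[
\int\chi\,(|\nabla u|^2-G\cdot u)=-\int\chi'\Big(u\cdot\partial_yu-u_3\big(p+\tfrac12|u|^2\big)\Big).
\]
The horizontal average of the last bracket is $U\cdot U'-U\cdot R+J=\sigma\cdot U+J$. Letting $\chi$ tend to the indicator function of $(-\infty,y)$, we find
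\[
D(y)=\int_{-1}^yG\cdot U\dd t+\sigma(y)\cdot U(y)+J(y).
\]
This is \eqref{energy}, because $\sigma'=-G$ and $U(-1)=0$. Identity \eqref{energy.v} follows from $d=\ol{|\nabla v|^2}+|U'|^2$ and \eqref{mean}.
\end{proof}

\subsection{Pressure estimate}
The point of the next lemma is that $|U(y)|$ does not appear in it.

\begin{lemma}\label{lem.pres}
For $2\le y\le H-2$,
\[
\|q\|_{L^2(S(y))}\lesssim1+d^*(y)+e^{-(H-y)/2}H\,D(H).
\]
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty((0,H))$ equal $1$ on $[1,H-1]$, with $|\chi|+|\chi'|+|\chi''|\lesssim1$. Let $\Sigma_-=\T\times(0,1)$ and $\Sigma_+=\T\times(H-1,H)$. By \eqref{pres},
\[
-\Delta(\chi q)=\chi\nabla\cdot f-2\partial_y(\chi'q)+\chi''q=\sum_{|\alpha|\le2}\partial^\alpha g_\alpha .
\]
Here the $g_\alpha$ are compactly supported in $\T\times(0,H)$, have zero horizontal mean, and satisfy
\[
|g_\alpha|\lesssim|(v\otimes v)^\sharp|+|v_3U'|+1_{\Sigma_-\cup\Sigma_+}|q| .
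\]
On the Fourier mode $k\in\Z^2\setminus\{0\}$, the operator $(-\Delta)^{-1}$ is the convolution in $y$ with $e^{-|k||t|}/(2|k|)$. So $\partial^\alpha(-\Delta)^{-1}$ is the convolution with a kernel bounded by $|k|e^{-|k||t|}$, plus a Dirac mass if $\partial^\alpha=\partial_y^2$. The weight $\omega(t)=e^{-|t-y|/2}$ satisfies $\omega(t)\le e^{|t-t'|/2}\omega(t')$, and $\int|k|e^{-|k||t|+|t|/2}\dd t\le4$. Young's inequality and Parseval's identity therefore give
\[
\|\omega\chi q\|_{L^2}\lesssim\sum_\alpha\|\omega g_\alpha\|_{L^2}.
\]

On any unit slab $\Sigma\subset\T\times(0,H)$ we have $\|v\|_{H^1(\Sigma)}\lesssim\|\nabla u\|_{L^2(\Sigma)}$. The embeddings of $H^1$ into $L^4$ and into $L^\infty_yL^2_x$ yield
\[
\|v\otimes v\|_{L^2(\Sigma)}+\|v_3U'\|_{L^2(\Sigma)}\lesssim\int_\Sigma|\nabla u|^2 .
\]
Summing over the slabs with the weight $\omega$, we see that these terms contribute at most $Cd^*(y)$.

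It remains to bound $q$ on $\Sigma_\pm$. We have $\nabla q=\nabla\cdot(\nabla u-u\otimes u)^\sharp$, and $u$ vanishes for $y<-1$. Hence Ne\v{c}as' inequality gives
\[
\|q\|_{L^2(\Sigma_-)}\lesssim1+D(1),\qquad\|q\|_{L^2(\Sigma_+)}\lesssim1+H\,D(H).
\]
On these two slabs $\omega\lesssim e^{-y/2}$ and $\omega\lesssim e^{-(H-y)/2}$, respectively. Since $e^{-y/2}D(1)\lesssim d^*(y)$, the lemma follows.
\end{proof}

\subsection{Velocity estimate}

\begin{proposition}\label{prop.unif}
There are absolute constants $\delta_0\in(0,1)$ and $C_1$ with the following property. Assume that $\Lambda\ge1$, $H\ge C_1\Lambda$, $D(H)\le\delta_0H^3$, and $|\sigma|\le\Lambda$ on $[-1,H]$. Then
\[
d^*(y)+\|q\|_{L^2(S(y))}\lesssim\Lambda^3\qquad\text{for }2\le y\le3H/4 .
\]
\end{proposition}

\begin{proof}
For $2\le y\le7H/8$, the last term in Lemma \ref{lem.pres} is at most $e^{-H/16}H^4\lesssim1$. Thus $\|q\|_{L^2(S(y))}\lesssim1+d^*(y)$, and it suffices to estimate $d^*$. Since $\|v\|_{H^1(S(y))}^2\lesssim d^*(y)$, we also obtain
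\begin{equation}\label{flux}
\int_{y-1}^{y+1}|J|\dd t\lesssim1+d^*(y)^{3/2},\qquad2\le y\le7H/8 .
\end{equation}

Fix $y_0\in[2,3H/4]$ and put $Z(r)=\int_{|y-y_0|<r}d\dd y$. For a constant $\delta\in(0,1)$ to be chosen, consider the statement
\begin{equation}\tag{P$_r$}
Z(s)\le\delta s^3\qquad\text{for all }s\ge r .
\end{equation}
If (P$_r$) holds and $r\ge1$, then a decomposition into dyadic shells around $y_0$ gives
\begin{equation}\label{dstar}
\int_{|y-y_0|<2r}d^*\dd y\lesssim Z(4r)+\sum_{j\ge2}e^{-2^{j-2}}Z(2^{j+1}r)\lesssim\delta r^3 .
\end{equation}

We claim that, for suitable absolute constants $\delta$ and $K\ge4$, (P$_r$) implies (P$_{r/2}$) whenever $K\Lambda\le r\le H/16$. By \eqref{dstar}, the interval $(y_0+r+1,y_0+2r-1)$ contains a point where $d^*\lesssim\delta r^2$. By \eqref{flux}, there is then $y_2\in(y_0+r,y_0+2r)$ with
\[
|J(y_2)|\lesssim1+\delta^{3/2}r^3 .
\]
If $y_0-2r\ge1$, we find in the same way $y_1\in(y_0-2r,y_0-r)$ with the same bound. Otherwise we take $y_1=-1$ and put $J(-1)=0$, which is consistent with \eqref{energy}. In both cases $y_2-y_1\le4r+2$. From \eqref{energy} and $\sigma\cdot U'\le\frac12\Lambda^2+\frac12d$ we get
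\[
Z(r)\le D(y_2)-D(y_1)\le\Lambda^2(y_2-y_1)+2|J(y_1)|+2|J(y_2)|\le C\big(K^{-2}+\delta^{3/2}\big)r^3 .
\]
We choose first $\delta$ and then $K$ so that the right-hand side is at most $\delta(r/2)^3$. This proves the claim.

Now let $\delta_0=16^{-3}\delta$ and $C_1=16K$. Then (P$_{H/16}$) holds. By repeated halving, (P$_r$) holds for some $r\in[K\Lambda/2,K\Lambda)$. Since $d^*(y_0)\lesssim d^*(y)$ for $|y-y_0|\le1$, estimate \eqref{dstar} gives $d^*(y_0)\lesssim\Lambda^3$.
\end{proof}

\subsection{Interior regularity}
We need higher derivative estimates that are uniform in the size of $U$ and linear in the fluctuation.

\begin{lemma}\label{lem.int}
There is an absolute constant $N_1$ with the following property. If $2\le y_0\le H-2$, $B\ge1$, and
\[
\|\nabla u\|_{L^2(S(y_0))}+\|q\|_{L^2(S(y_0))}+|\sigma(y_0)|+|G|\le B,
\]
then $E(y_0)\lesssim B^{N_1}m(y_0)$.
\end{lemma}

\begin{proof}
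Let $c=U(y_0)$ and $\tilde u=u-c$. Then
\[
(-\Delta+c\cdot\nabla)v+\nabla q=-\nabla\cdot F,\qquad-\Delta q=\nabla\cdot\nabla\cdot F,
\]
where
\[
F=(\tilde u\otimes\tilde u)^\sharp=\big(v\otimes\tilde u+(U-c)\otimes v\big)^\sharp .
\]
The symbol of $-\Delta+c\cdot\nabla$ has modulus at least $|\xi|^2$, and $|\xi|\ge1$ on the modes with $k\ne0$. Hence, for every $t\in\R$ and every smooth compactly supported $g$ with $\bar g=0$,
\begin{equation}\label{drift}
\|g\|_{H^{t+2}}\lesssim\|(-\Delta+c\cdot\nabla)g\|_{H^t}.
\end{equation}
The same holds with $c$ replaced by $0$. Note also that cut-off functions of $y$ commute with $c\cdot\nabla$.

For $s=1,\frac32,\dots,5$, let $S_s=\T\times(y_0-1/s,y_0+1/s)$ and
\[
X_s=\|v\|_{H^s(S_s)}+\|q\|_{H^{s-1}(S_s)},\qquad Y_s=B+\|\tilde u\|_{H^s(S_s)}.
\]
By \eqref{product}, $\|F\|_{H^{s-1/2}(S_s)}\lesssim Y_sX_s$. Applying \eqref{drift} to a cut-off of $q$, we bound $q$ in $H^{s-1/2}$ by $CY_sX_s$ on a slab between $S_{s+1/2}$ and $S_s$. Applying it next to a cut-off of $v$, we obtain
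\[
X_{s+1/2}\lesssim Y_sX_s .
\]
Moreover, $U'=\sigma+\ol{\tilde u_3\tilde u_h}$ by \eqref{mean}, so \eqref{product} gives
\[
Y_{s+1/2}\lesssim X_{s+1/2}+Y_s^2 .
\]
We start from $X_1\lesssim m(y_0)\le B$ and $Y_1\lesssim B$. After eight steps, $X_5\lesssim B^{N_1}m(y_0)$. Finally $E(y_0)\lesssim X_5$ by the Sobolev embedding.
\end{proof}

By \eqref{mean} we have $|U'|\lesssim|\sigma|+E^2$ and $|U''|\lesssim|G|+E^2$. Also $|U(2)|^2\le3D(2)\lesssim d^*(2)$. Proposition \ref{prop.unif} and Lemma \ref{lem.int} therefore have the following consequence.

\begin{corollary}\label{cor.A}
Under the assumptions of Proposition \ref{prop.unif}, let $A=C_2\Lambda^{N_2}$, where $C_2$ and $N_2$ are sufficiently large absolute constants. Then $D(2)+|U(2)|\le A$, and on $[2,3H/4]$,
\begin{equation}\label{HA}
E\le Am,\qquad E+m+|\sigma|+|U'|+|U''|\le A .
\end{equation}
\end{corollary}

\section{Decay of the fluctuation}\label{sec.decay}
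Throughout this section, $u$ is a weak solution in $\Omega_H$, and $I\subset[2,H-2]$ is a compact interval on which \eqref{HA} holds. We assume that $A$ exceeds a sufficiently large absolute constant and that
\begin{equation}\label{Gsmall}
|G|\le A^{-138}.
\end{equation}
We put $\ell=A^{21}$. A height $y\in I$ is called \emph{critical} if
\[
|\sigma(y)|\ge\tfrac12\qquad\text{and}\qquad|U(y)|\le A^{66}.
\]

\subsection{Decay away from critical heights}

\begin{proposition}\label{prop.decay}
If $[y_0-\ell,y_0+\ell]\subset I$ and $y_0$ is not critical, then
\[
m(y_0)\le\frac12\max_{|y-y_0|\le\ell}m(y).
\]
\end{proposition}

\begin{proof}
Let $y_0-\ell\le y_1<y_2\le y_0+\ell$. In Steps 1--4, integrals without limits are taken over $\T\times(y_1,y_2)$, and $[g]=\bar g(y_2)-\bar g(y_1)$. We set
\[
\eta=A^{-11},\qquad\mathcal R=E(y_1)^2+E(y_2)^2+\eta\int_{y_1}^{y_2}E^2\dd y .
\]
The main task is to prove
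\begin{equation}\label{goal}
\int|\nabla v|^2\lesssim A^5\mathcal R .
\end{equation}
We will use that $|J|\lesssim E^2+E^3\lesssim AE^2$.

Suppose first that $|\sigma(y_0)|<1/2$. Then $|\sigma|\le1$ on $[y_1,y_2]$ by \eqref{Gsmall}. By \eqref{mean} and \eqref{Rbound},
\[
-R\cdot U'=-R\cdot\sigma-|R|^2\le\tfrac12\ol{|\nabla v|^2}.
\]
So \eqref{goal} follows at once from \eqref{energy.v}. In Steps 1--3 we treat the remaining case, in which $c:=U(y_0)$ satisfies $|c|>A^{66}$.

\medskip\noindent{\bf Step 1: Reduction to a line of frequencies.}
For $|y-y_0|\le\ell$ we have $|U-c|\le A\ell$. We write \eqref{fluct} as
\[
c\cdot\nabla v=\Delta v-\nabla q-(U-c)\cdot\nabla v-v_3U'-(v\cdot\nabla v)^\sharp
\]
and differentiate at most once. By \eqref{HA},
\begin{equation}\label{cgrad}
|c\cdot\nabla\partial^\alpha v|+|\nabla_x\partial^\alpha v|\lesssim A\ell E\qquad\text{for }|\alpha|\le1 .
\end{equation}
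Let $K=|c|^{1/2}$. Suppose that $k,k'\in\Z^2$ are linearly independent, with $|k|,|k'|\le K$ and $|c\cdot k|,|c\cdot k'|<K/2$. Then
\[
|c|\le|c|\,|\det(k,k')|=\big|(c\cdot k)k'-(c\cdot k')k\big|<K^2=|c|,
\]
which is impossible. Hence there is a primitive vector $n\in\Z^2$ such that
\begin{equation}\label{nonres}
|k|+|c\cdot k|\ge K/2\qquad\text{for all }k\in\Z^2\setminus\Z n .
\end{equation}
Let $P$ be the projection onto the Fourier modes $k\in\Z n$, that is,
\[
Pg(x,y)=\frac1{2\pi}\int_0^{2\pi}g(x+tn^\perp,y)\dd t .
\]
It commutes with derivatives and is a contraction on every $L^r(\T)$. We put
\[
w=Pu=U+Pv,\qquad z=u-w=v-Pv .
\]
Both fields are divergence-free, and $|\nabla^jz|\lesssim E$ for $j\le3$. We have $A\ell/K\le\eta$. Thus \eqref{cgrad}, \eqref{nonres} and Parseval's identity give
\begin{equation}\label{zsmall}
\ol{|z|^2+|\nabla z|^2}\lesssim\eta^2E^2 .
\end{equation}

\medskip\noindent{\bf Step 2: Enstrophy of the planar flow.}
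Since $P(u\otimes u)=w\otimes w+P(z\otimes z)$, the field $w$ solves
\[
-\Delta w+w\cdot\nabla w+\nabla Pp=G-h,\qquad h=P(z\cdot\nabla z).
\]
Let $e=n/|n|$, $\partial_e=e\cdot\nabla_x$ and $w_e=e\cdot w$. Since $w$ is constant in the direction $n^\perp$, we have
\[
\partial_ew_e+\partial_yw_3=0,\qquad w\cdot\nabla=w_e\partial_e+w_3\partial_y\quad\text{on such functions}.
\]
So $(w_e,w_3)$ solves the two-dimensional Navier--Stokes system with a force. Its vorticity $\zeta=\partial_ew_3-\partial_yw_e$ satisfies
\[
-\Delta\zeta+w\cdot\nabla\zeta=g,\qquad g=\partial_y(e\cdot h)-\partial_eh_3 .
\]
By \eqref{zsmall},
\[
\ol{|g|}\lesssim\ol{|z||\nabla^2z|+|\nabla z|^2}\lesssim\eta E^2 .
\]

We now remove the vorticity of the laminar profile by setting $\theta=\zeta+e\cdot\sigma$. Since $\bar\zeta=-e\cdot U'$, equation \eqref{mean} gives $\theta=\zeta^\sharp-e\cdot R$. Therefore $|\theta|+|\nabla\theta|\lesssim E+E^2\lesssim AE$. Moreover,
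\[
-\Delta\theta+w\cdot\nabla\theta=g-(e\cdot G)w_3 .
\]
We multiply by $\theta$ and integrate. As $|w_3|\le E\le A$ and $|G|\le\eta$, we obtain
\begin{equation}\label{enstrophy}
\int|\nabla\theta|^2=\Big[\theta\,\partial_y\theta-\tfrac12w_3\theta^2\Big]+\int g\theta-(e\cdot G)\int w_3\theta\lesssim A^3\mathcal R .
\end{equation}

\medskip\noindent{\bf Step 3: Vertical velocity and energy.}
We have $\Delta w_3=\partial_e\zeta=\partial_e\theta$, and so
\[
\int|\nabla w_3|^2=[w_3\partial_yw_3]-\int w_3\partial_e\theta .
\]
Since $\bar w_3=0$, the Poincar\'e inequality and \eqref{enstrophy} give $\int w_3^2\lesssim A^3\mathcal R$. Together with \eqref{zsmall}, this yields
\[
\int v_3^2\lesssim A^3\mathcal R .
\]
The production term in \eqref{energy.v} contains the factor $v_3$. Hence
\[
\int|\nabla v|^2\le CA\mathcal R+A\int|v_3||v|\le CA\mathcal R+\frac12\int|\nabla v|^2+\frac{A^2}2\int v_3^2 .
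\]
This proves \eqref{goal}.

\medskip\noindent{\bf Step 4: Pressure.}
From now on we treat both cases together. The field $f$ in \eqref{pres} satisfies $|f|\lesssim AE$ and $\ol{|f|^2}\lesssim A^2\,\ol{|\nabla v|^2}$. Multiplying \eqref{pres} by $q$, we get
\[
\int|\nabla q|^2=[q\,\partial_yq+qf_3]-\int f\cdot\nabla q .
\]
By \eqref{goal} and the Poincar\'e inequality, $\int q^2\lesssim A^7\mathcal R$. With $\rho(y)=\ol{|\nabla v|^2+q^2}(y)$, we have thus shown
\[
\int_{y_1}^{y_2}\rho\dd y\lesssim A^7\mathcal R .
\]

\medskip\noindent{\bf Step 5: Conclusion.}
Recall that $E\le Am$ and $m(y)^2=\int_{y-1}^{y+1}\rho\dd t$. Therefore
\[
\int_{y_1}^{y_2}E^2\dd y\le2A^2\Big(\int_{y_1}^{y_2}\rho\dd y+m(y_1)^2+m(y_2)^2\Big).
\]
Since $A^9\eta=A^{-2}$, the integral of $\rho$ can be absorbed when $A$ is large. We arrive at
\begin{equation}\label{SV}
\int_{y_1}^{y_2}\rho\dd y\le A^{10}\big(m(y_1)^2+m(y_2)^2\big).
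\end{equation}
In particular, $m(y_0)^2\le A^{10}\big(m(y_0-r)^2+m(y_0+r)^2\big)$ for $1\le r\le\ell$. We integrate this over $r\in(1,\ell-1)$ and use \eqref{SV} once more:
\[
(\ell-2)\,m(y_0)^2\le2A^{10}\int_{y_0-\ell}^{y_0+\ell}\rho\dd y\le4A^{20}\max_{|y-y_0|\le\ell}m(y)^2 .
\]
Since $\ell=A^{21}$ and $A$ is large, the proposition follows.
\end{proof}

\begin{corollary}\label{cor.decay}
If $[y_1,y_2]\subset I$ and $(y_1,y_2)$ contains no critical height, then
\[
m(y)\le2A\cdot2^{-\min\{y-y_1,\,y_2-y\}/\ell}\quad\text{on }[y_1,y_2],\qquad\int_{y_1}^{y_2}|R|\dd y\lesssim A^{25}.
\]
\end{corollary}

\begin{proof}
By Proposition \ref{prop.decay} and induction on $j$, we have $m\le2^{-j}A$ at all points of $[y_1,y_2]$ whose distance to both endpoints is at least $j\ell$. The second estimate follows from $|R|\le E^2\le A^2m^2$.
\end{proof}

\subsection{Location of the critical heights}
The next lemma says that a flow carrying a stress of order one cannot remain slow over a long distance.

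\begin{lemma}\label{lem.accel}
Let $y_1<y_2$ be critical heights with $|G|(y_2-y_1)^2\le1$. Then $y_2-y_1<A^{68}$.
\end{lemma}

\begin{proof}
Suppose that $y_2-y_1\ge A^{68}$. Then $|G|(y_2-y_1)\le1/4$, so $|\sigma|\ge1/4$ on $[y_1,y_2]$. By \eqref{mean} and \eqref{Rbound}, $|\sigma|\le d^{1/2}+d/2$. Hence $d\ge1/25$ on this interval. On the other hand, \eqref{energy} and \eqref{HA} give
\begin{align*}
\int_{y_1}^{y_2}d\dd y
&=\sigma(y_1)\cdot\big(U(y_2)-U(y_1)\big)+\int_{y_1}^{y_2}(\sigma-\sigma(y_1))\cdot U'\dd y+J(y_2)-J(y_1)\\
&\le2A^{67}+A+CA^3 .
\end{align*}
This is less than $A^{68}/25$ for large $A$, a contradiction.
\end{proof}

\section{Large-scale regularity}\label{sec.reg}

\subsection{Proof of Theorem \ref{thm.reg}}
Here $G=0$ and $\sigma=\lambda$. We take $\delta_0$ from Proposition \ref{prop.unif} and $A$ from Corollary \ref{cor.A}. The results of Section \ref{sec.decay} then apply on $I=[2,3H/4]$.

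If $|\lambda|<1/2$, there is no critical height. If $|\lambda|\ge1/2$, then $y=2$ is critical, because $|U(2)|\le A$. In that case Lemma \ref{lem.accel} shows that all critical heights are less than $2+A^{68}$. So in both cases Corollary \ref{cor.decay} applies on $[2+A^{68},3H/4]$. Using also $m\le A$ for $y\le2A^{70}$, we obtain
\[
m(y)\lesssim Ae^{-y/A^{70}}\qquad\text{for }2\le y\le H/3 .
\]
By \eqref{HA}, it follows that
\begin{equation}\label{Edecay}
E+|R|+\ol{v_3^2}\lesssim A^3e^{-y/A^{70}}\qquad\text{for }2\le y\le H/3 .
\end{equation}
Set $b=U(H/3)-\lambda H/3$. By \eqref{mean},
\[
U(y)-\lambda y-b=-\int_y^{H/3}R\dd t,\qquad U'-\lambda=R,\qquad p-c_p=q-\ol{v_3^2}.
\]
Hence the left-hand side of \eqref{est.reg} is at most $CA^{73}e^{-y/A^{70}}$. Taking $y=2$, we find $|b|\lesssim A^{73}$. Finally $D(2)\le A$. Since $A$ is a fixed power of $\Lambda$ times a constant, the theorem follows by choosing $C_0$ and $N$ large. \qed

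\subsection{Liouville theorem}

\begin{proof}[Proof of Corollary \ref{cor.liou}]
A boundary layer has $D(H)=O(H)$, so it satisfies \eqref{growth}. Conversely, assume \eqref{growth}, and let $\lambda$ be the wall stress. Theorem \ref{thm.reg} applies along a sequence $H_j\to\infty$ and gives vectors $b_j$ with $|b_j|\le L$. The constant $c_p$ is the one in \eqref{mean}, so it does not depend on $j$. Passing to a convergent subsequence of $(b_j)$, we obtain \eqref{est.reg} for all $y\ge2$.
\end{proof}

\section{Boundary layers and wall laws}\label{sec.law}

\subsection{Flows in a rough channel}

\begin{proof}[Proof of Theorem \ref{thm.channel}]
{\bf Step 1: Existence and uniform bounds.}
Every weak solution can be tested against itself. This gives
\[
\|\nabla u\|_{L^2}^2=\int G\cdot u\le|G|(H+2)^{3/2}\|\nabla u\|_{L^2},
\]
and hence $\|\nabla u\|_{L^2}^2\lesssim\Lambda^2H$. The same bound holds for Galerkin approximations in $V(\mathcal C_H)$. After extension by zero, this space embeds compactly into $L^4$. So a weak solution exists by Leray's classical argument; see \cite[Chapter IX]{Galdi}.

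Let $u$ be any weak solution. Since $\sigma$ is affine, \eqref{mean} and \eqref{Rbound} give
\[
|\sigma(H/2)|=\Big|\frac1H\int_0^H(U'-R)\dd y\Big|\le\frac1H\int_0^H\big(d^{1/2}+d\big)\dd y\lesssim\Lambda^2 .
\]
Thus $|\sigma|\lesssim\Lambda^2$ on $[-1,H+1]$.

The restriction of $u$ to $\{y<H\}$ is a weak solution in $\Omega^-_H$. Likewise, the reflected field
\begin{equation}\label{reflect}
(u_h,-u_3)(x,H-y)
\end{equation}
is a weak solution in $\Omega_H^+$, and its stress at height $y$ is $-\sigma(H-y)$. If $C_0$ and $N$ are large, Corollary \ref{cor.A} applies to both fields, with $\Lambda$ replaced by $C\Lambda^2$. We obtain a number $A$, equal to a constant times a fixed power of $\Lambda$, such that \eqref{HA} holds on $I=[2,H-2]$ and
\begin{equation}\label{nearwall}
D(2)+|U(2)|+|U(H-2)|\lesssim A .
\end{equation}
Enlarging $C_0$ and $N$, we may assume that $H\ge\Lambda A^{138}$. Then \eqref{Gsmall} holds.

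\medskip\noindent{\bf Step 2: The critical heights are close to the walls.}
Let $\mathcal K$ be the compact set consisting of the critical heights and the two endpoints of $I$. Then $|U|\le A^{66}$ on $\mathcal K$. We call the components of $I\setminus\mathcal K$ \emph{gaps}. A gap is \emph{long} if its length is at least $A^{67}$.

For a gap $(y_1,y_2)$, equation \eqref{mean} and Corollary \ref{cor.decay} give
\[
(y_2-y_1)\Big|\sigma\Big(\frac{y_1+y_2}2\Big)\Big|=\Big|U(y_2)-U(y_1)-\int_{y_1}^{y_2}R\dd y\Big|\le3A^{66}.
\]
So $|\sigma|<1/2$ at the midpoint of every long gap. The set $\{y\in(2,H-2)~|~|\sigma(y)|<1/2\}$ is an interval that does not meet $\mathcal K$, and hence it lies in a single gap. Therefore there is at most one long gap.

We claim that every closed interval $I'\subset I$ of length $A^{69}$ meets a long gap. If not, every open subinterval of $I'$ of length $A^{67}$ contains a critical height. Then there are critical heights $y_1,y_2$ with $A^{68}\le y_2-y_1\le A^{69}$. By \eqref{Gsmall}, this contradicts Lemma \ref{lem.accel}.

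We apply the claim at both ends of $I$. It follows that there is exactly one long gap, and that it contains $[2+A^{69},H-2-A^{69}]$.

\medskip\noindent{\bf Step 3: Proof of (i).}
As in \eqref{Edecay}, Corollary \ref{cor.decay} now gives
\[
E+|R|+\ol{v_3^2}\lesssim A^3e^{-\min\{y,H-y\}/A^{70}}\qquad\text{on }I .
\]
We define
\begin{equation}\label{Ueff}
\Ue(y)=U(H/2)+\int_{H/2}^y\sigma\dd t .
\end{equation}
This is a Poiseuille profile, and $U-\Ue=\int_{H/2}^yR\dd t$. So \eqref{est.channel} follows as in Section \ref{sec.reg}. Moreover $|\lambda^\pm|\lesssim\Lambda^2$, and $|b^\pm|\lesssim A^{73}$ by \eqref{nearwall}.

\medskip\noindent{\bf Step 4: Proof of (ii).}
By reflection, it suffices to consider the lower wall. Let $u_j$ be weak solutions with $H_j\to\infty$ and $|G_j|H_j\le\Lambda$. We must show that a subsequence of $(\lambda_j^-,b_j^-)$ converges to a point of $\W(\Omega^-)$.

By (i), we may assume that $(\lambda_j^-,b_j^-)\to(\lambda,b)$. Since $G_j\to0$, the profiles \eqref{Ueff} converge locally uniformly to $\lambda y+b$, together with their derivatives. By \eqref{est.channel} and \eqref{nearwall}, the sequence $(u_j)$ is bounded in $H^1(\T\times(-2,Y))$ for every $Y$. A subsequence converges weakly in all these spaces, and strongly in $L^4_{\rm loc}$, to a field $u$. The space $H_0^1(\Omega^-)$ is weakly closed, and \eqref{weak} passes to the limit. Hence $u$ is a weak solution in $\Omega^-$ with $G=0$. Estimate \eqref{est.channel} also passes to the limit:
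\[
|u-\lambda y-b|+|\nabla(u-\lambda y)|\le Le^{-y/L}\qquad\text{for }y\ge2 .
\]
Thus $u$ is a boundary layer, and $(\lambda,b)\in\W(\Omega^-)$.
\end{proof}

\subsection{Construction of the boundary layers}

\begin{proof}[Proof of Theorem \ref{thm.exist}]
Take $\Omega^-=\Omega^+=\Omega$, $G=2\lambda/H$ and $\Lambda=1+2|\lambda|$. We carry out the Galerkin construction in the closed subspace of $V(\mathcal C_H)$ of fields that are invariant under the reflection \eqref{reflect}. We obtain an invariant field $u_H$ that satisfies \eqref{weak} for invariant test fields. Both sides of \eqref{weak} are unchanged when $\varphi$ is replaced by its average over the symmetry group. So $u_H$ is a weak solution in $\mathcal C_H$.

By symmetry, its stress satisfies $\sigma(H-y)=-\sigma(y)$. Hence $\sigma(y)=G(H/2-y)$, and $\lambda^-=\sigma(0)=\lambda$ for every $H$. By Step 4 of the preceding proof, a sequence $u_{H_j}$ with $H_j\to\infty$ converges to a boundary layer with shear $\lambda$.

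If $\Omega$ is invariant under translations in $x_2$ and $\lambda_2=0$, we add these translations and the reflection in $x_2$ to the symmetry group. Then the fields $u_H$, and their limit, are independent of $x_2$ and have $u_2=0$.
\end{proof}

\subsection{Comparison with the Navier wall law}\label{sub.navier}
Let $\dot V$ be the space of divergence-free fields $\varphi\in H^1_{\rm loc}(\T\times\R)^3$ such that $\nabla\varphi\in L^2$ and $\chi(y)\varphi\in H_0^1(\Omega)^3$ for all $\chi\in C_c^\infty(\R)$. It is a Hilbert space with the norm $\|\nabla\varphi\|:=\|\nabla\varphi\|_{L^2}$, and $|\bar\varphi(0)|\le\|\nabla\varphi\|$. For $\mu\in\R^2$, define $\psi^\mu\in\dot V$ by
\begin{equation}\label{stokes}
\int\nabla\psi^\mu:\nabla\varphi=\mu\cdot\bar\varphi(0)\qquad\text{for all }\varphi\in\dot V,
\end{equation}
and put $M\mu=\ol{\psi^\mu}(0)$. The matrix $M$ is symmetric, and $u_{\rm S}^\mu=\mu y_++\psi^\mu$ solves the Stokes system in $\Omega$.

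Horizontal test fields $\varphi(y)$ show that $\ol{\psi^\mu}=M\mu$ for all $y\ge0$. For $y>0$, the other Fourier modes of $\psi^\mu$ are affine functions of $y$ times $e^{-|k|y}$; see \cite[Section 3]{HZ}. Together with $\|\nabla\psi^\mu\|\le|\mu|$, this gives
\begin{equation}\label{stokes.decay}
|\nabla\psi^\mu|\lesssim|\mu|e^{-y/2}\qquad\text{for }y\ge2 .
\end{equation}
Thus $u_{\rm S}^\mu$ is the classical first-order boundary layer, and $b=M\lambda$ is the Navier law.

\begin{proof}[Proof of Proposition \ref{prop.law}]
The fibers are nonempty by Theorem \ref{thm.exist} and bounded by Corollary \ref{cor.liou}. The estimates of that corollary are uniform for bounded $\lambda$. So $\W(\Omega)$ is closed, by the compactness argument in Step 4 above.

Write a boundary layer as $u=\lambda y_++\psi$. By Corollary \ref{cor.liou}, $\psi\in\dot V$, and $\nabla\psi$ and $J$ decay exponentially. For $y>0$, identity \eqref{energy} reads $D(y)=\lambda\cdot U(y)+J(y)$, while
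\[
D(y)=\int_{\Omega_y}|\nabla\psi|^2+2\lambda\cdot\big(\bar\psi(y)-U(0)\big)+|\lambda|^2y,\qquad U(y)=\lambda y+\bar\psi(y).
\]
Letting $y\to\infty$, we get
\begin{equation}\label{psi}
\|\nabla\psi\|^2=2\lambda\cdot U(0)-\lambda\cdot b .
\end{equation}
By \eqref{stokes},
\[
\|\nabla(\psi-\psi^\lambda)\|^2=\|\nabla\psi\|^2-2\lambda\cdot U(0)+\lambda\cdot M\lambda .
\]
These two identities prove \eqref{defect}.

Now let $|\lambda|\le1$. We have $b=U(0)+\int_0^\infty R\dd y$, and $\int_0^\infty|R|\dd y\le\frac12\|\nabla\psi\|^2$ by \eqref{Rbound}. So \eqref{psi} gives $\|\nabla\psi\|^2\le|\lambda|\|\nabla\psi\|+\frac12\|\nabla\psi\|^2$. Therefore
\begin{equation}\label{small}
\|\nabla\psi\|\le2|\lambda|,\qquad|b-U(0)|\le2|\lambda|^2 .
\end{equation}

We next claim that, for every $\varphi\in\dot V$ whose gradient decays exponentially,
\begin{equation}\label{test}
\int\nabla\psi:\nabla\varphi=\lambda\cdot\bar\varphi(0)+\int(u\otimes u):\nabla\varphi .
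\end{equation}
If $\varphi$ has bounded support, this is \eqref{weak}. In general, we apply it to $\chi\varphi-\chi'\nabla_x\Delta_x^{-1}\varphi_3$, where $\chi(y)$ decreases from $1$ to $0$ on $(Y,Y+1)$. All the errors caused by the cut-off are exponentially small in $Y$, except for $\int\chi'\,\bar\varphi\cdot(\bar\psi'-R)\dd y$. This term vanishes by \eqref{mean}. Letting $Y\to\infty$ proves the claim.

We take $\varphi=\psi^\mu$ in \eqref{test}. By \eqref{stokes}, \eqref{stokes.decay} and \eqref{small},
\[
\big|\mu\cdot(U(0)-M\lambda)\big|=\Big|\int(u\otimes u):\nabla\psi^\mu\Big|\lesssim|\lambda|^2|\mu| .
\]
Together with \eqref{small}, this gives $|b-M\lambda|\lesssim|\lambda|^2$.

Finally, let $u$ and $\hat u$ be two boundary layers with the same shear $|\lambda|\le1$, and let $\varphi=\hat u-u$. We subtract the two identities \eqref{test} and integrate by parts. The boundary terms at infinity vanish, since $\hat u_3$ and $\varphi_3$ decay exponentially. We obtain
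\[
\|\nabla\varphi\|^2=-\int(\varphi\cdot\nabla u)\cdot\varphi=-\int_{\{y>0\}}\varphi_3\,\lambda\cdot\varphi^\sharp-\int(\varphi\cdot\nabla\psi)\cdot\varphi .
\]
The first term on the right is at most $|\lambda|\|\nabla\varphi\|^2$. On the slab $\Sigma_j=\T\times(j,j+1)$, $j\ge-1$, we have $\|\varphi\|_{L^4(\Sigma_j)}^2\lesssim(j+2)\|\nabla\varphi\|^2$. Also $\|\nabla\psi\|_{L^2(\Sigma_j)}\lesssim\min\{|\lambda|,e^{-j/C_0}\}$, by \eqref{small} and Corollary \ref{cor.liou}. Summing over $j$, we find $\|\nabla\varphi\|^2\lesssim|\lambda|^{1/2}\|\nabla\varphi\|^2$. Hence $\varphi=0$ if $|\lambda|$ is small.
\end{proof}

\subsection{An example in two dimensions}\label{sub.example}
Let $\Omega=\{y>\gamma(x_1)\}$, where $\gamma$ is a non-constant periodic Lipschitz function with values in $[-1,0]$. Let $\lambda=(\lambda_1,0)$ with $\lambda_1\ne0$. We show that
\[
\lambda\cdot b<\lambda\cdot M\lambda\qquad\text{whenever }(\lambda,b)\in\W(\Omega).
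\]
So the Navier law is not exact at any such shear.

Suppose that equality holds. By \eqref{defect}, $u=u_{\rm S}^\lambda$, and this field is planar by uniqueness in \eqref{stokes}. It solves both the Stokes and the Navier--Stokes systems. Hence its vorticity $\zeta=\partial_1u_3-\partial_yu_1$ satisfies $\Delta\zeta=0$ and $u\cdot\nabla\zeta=0$ in $\Omega$, and it is bounded at infinity.

If $\zeta$ is not constant, let $k\ge1$ be the lowest nonzero frequency in its Fourier series for $y>0$. As $y\to\infty$, we have $|\nabla\zeta|=O(e^{-ky})$ and $\partial_1\zeta=e^{-ky}(a(x_1)+o(1))$ with $a\not\equiv0$. Then
\[
u\cdot\nabla\zeta=\lambda_1ye^{-ky}\big(a(x_1)+o(1)\big)\not\equiv0,
\]
a contradiction. So $\zeta$ is constant for $y>0$, and hence in $\Omega$ by analyticity. It follows that $u_3\in H_0^1(\Omega)$ is harmonic, so $u_3=0$. Thus $u_1=\lambda_1y+b_1$ in $\Omega$. This function vanishes on $\Gamma$ only if $\gamma$ is constant, contrary to our assumption.

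\end{document}
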